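\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem*}{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Normal subgroups of Borel subgroups]
{Normal subgroups of Borel subgroups\\ and Hilbert's fourteenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

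\begin{abstract}
We show that a Borel subgroup of the complex simple group $G$ of type $\mathsf E_8$ has a normal unipotent subgroup $H$, of dimension $61$, such that the algebra $\CC[G/H]$ is not finitely generated.
Thus the finiteness theorem for invariants of unipotent radicals of parabolic subgroups does not extend to arbitrary normal subgroups of a Borel subgroup.
The proof reduces the question to linear sections of the ten-dimensional spinor variety, in which we find nontrivial additive torsors over elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

Fix a connected reductive algebraic group $G$ over $\CC$, a Borel subgroup $B \subset G$ with unipotent radical $U$, and a maximal torus $T \subset B$.
A closed unipotent subgroup $H \subset G$ is called a \textit{Grosshans subgroup} if the algebra $\CC[G/H]$ is finitely generated.
This is equivalent to finite generation of $\CC[Y]^H$ for every affine $G$-variety~$Y$.
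So Hilbert's fourteenth problem has a positive answer for all linear actions of such a group $H$ that extend to~$G$.
Nagata's counterexample~\cite{Nag} shows that some unipotent subgroups are not Grosshans.

The basic examples of Grosshans subgroups are $U$ itself~\cite{Had} and, more generally, the unipotent radicals of parabolic subgroups containing $B$; see \cite{HM, Gr83} and also~\cite{Don}.
All these groups are normal in~$B$.
The closed subgroups of $U$ normal in $B$ are finite in number and correspond to the so-called \textit{ad-nilpotent ideals} of the Lie algebra of~$B$.
This leads to the following question.

\begin{problem*}
Is every closed subgroup $H \subset U$ that is normal in $B$ a Grosshans subgroup of~$G$?
\end{problem*}

In the terminology of~\cite{Ber}, this is the \textit{Borel-regular} case\footnote{We believe that this case was first singled out by Donkin, but we have not verified the attribution.} of the conjecture made by Popov and Pommerening in the late 1970s, in which $H$ is only required to be normalized by~$T$.
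Apart from unipotent radicals of parabolic subgroups, a positive answer has been obtained in the following situations:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item
the positive roots that are not roots of $H$ are linearly independent (Grosshans~\cite{Gr86}); this includes the derived group of~$U$, studied in detail by Panyushev~\cite{Pan};

\item
$G$ is of type $\mathsf A_n$ with $n \le 4$, $\mathsf B_2$, or $\mathsf G_2$ (Tan; see~\cite{Tan});

\item
$G = \SL_n$ for any $n$ (the unpublished thesis of A'Campo-Neuen, and B\'erczi~\cite{Ber}, who treats a larger class of subgroups);

\item
$G$ is an orthogonal or symplectic group and $H$ is \textit{fat} in the sense of~\cite{Ber}.
\end{enumerate}
The introduction of~\cite{Ber} gives a fuller account of the history.

We prove that the answer to the problem is negative.
Let $G$ be simple of type~$\mathsf E_8$, with simple roots $\alpha_1, \ldots, \alpha_8$ and fundamental weights $\varpi_1, \ldots, \varpi_8$ numbered as in~\cite{Bou}.
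In the Dynkin diagram, the nodes $1,3,4,5,6,7,8$ form a chain and node $2$ is attached to node~$4$.
For a root $\beta$, let $m_i(\beta)$ be the coefficient of $\alpha_i$ in~$\beta$.
Put
\begin{equation} \label{eqn_h}
\mathfrak h = \bigoplus_{m_3(\beta) + 2m_6(\beta) \ge 4} \mathfrak g_\beta.
\end{equation}
This is clearly an ad-nilpotent ideal, so that $H = \exp \mathfrak h$ is a closed subgroup of $U$ normal in~$B$.
Its dimension is~$61$.

\begin{theorem} \label{thm_main}
For the above groups $G$ and $H$, none of the following algebras is finitely generated:
\begin{enumerate}[label=\textup{(\alph*)},ref=\textup{\alph*}]
\item \label{thm_main_a}
$\CC[\overline O]^H$, where $\overline O$ is the closure of the orbit of highest weight vectors in the simple $G$-module $V(\varpi_5)$;

\item \label{thm_main_b}
$\CC[G/H]$;

\item \label{thm_main_c}
$\CC[V(\varpi_5)]^H$ and $\CC[\mathfrak g \oplus \mathfrak g]^H$.
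\end{enumerate}
In particular, $H$ is not a Grosshans subgroup of~$G$.
\end{theorem}

Consequently, the Popov--Pommerening conjecture fails even if its hypothesis is strengthened from normalization by $T$ to normalization by~$B$, and the theorem of A'Campo-Neuen and B\'erczi for $\SL_n$ does not extend to all reductive groups.

Here is an outline of the proof.
Removing node $6$ from the Dynkin diagram leaves $\mathsf D_5 \times \mathsf A_2$.
The first component of the corresponding grading of $\mathfrak g$ is $S \otimes \CC^3$, where $S$ is a half-spin module of $\Spin_{10}$.
The ideal $\mathfrak h$ contains all higher components and meets the first one in $S^+ \otimes \CC^3$ for a four-dimensional subspace $S^+ \subset S$.
Let $\pi \colon S \to S/S^+$ be the projection.
We identify $\CC[\overline O]^H$ with the algebra of functions of a pure spinor $x$ and three vectors $w_1,w_2,w_3 \in S/S^+$ that depend only on $x$ and the classes of the $w_j$ modulo~$\pi(x)$.
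Ratios of such functions recover the span of $\pi(x), w_1, w_2, w_3$, which is a general four-dimensional subspace of~$S/S^+$.
Now $\pi$ maps the spinor variety onto a dense subset of an intersection of two quadrics, and the general fibers are orbits of a root subgroup.
Fixing the span therefore confines $\pi(x)$ to the cone over an elliptic quartic curve, and $x$ to the cone over a $\Ga$-torsor on this curve.
Specializing to a pair of diagonal quadrics, we show that the torsor is nontrivial.

The last step uses a known source of infinite generation, namely cones over such torsors.
They are among the examples studied by Brion~\cite{Bri}, and the use of elliptic curves for this purpose goes back to Rees~\cite{Ree}.
Our contribution is to find them behind a normal subgroup of a Borel subgroup.

Our argument needs characteristic zero and is specific to type~$\mathsf E_8$.
It does not decide the problem in positive characteristic or for the groups of types $\mathsf F_4$, $\mathsf E_6$, and~$\mathsf E_7$.

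In \S\,\ref{sect_prelim} we set up notation and recall the known facts that we need.
In \S\,\ref{sect_reduction} we prove a general reduction from algebras of invariants to linear sections.
The relevant sections of the spinor cone are analyzed in \S\,\ref{sect_spinor}.
In \S\,\ref{sect_E8} we return to $\mathsf E_8$ and prove Theorem~\ref{thm_main}.

\section{Preliminaries}
\label{sect_prelim}

\subsection{Notation and conventions}
\label{subsec_notation}

Unless another field is specified, the ground field is~$\CC$.
Varieties are reduced but need not be irreducible or affine.
We use the following notation.

$\CC[Y]$ is the algebra of global regular functions on a variety~$Y$;

$Y_f$ is the open set where $f \in \CC[Y]$ does not vanish, so that $\CC[Y_f] = \CC[Y][1/f]$;

$\Ga$ is the additive group of the field under consideration;

$M_z$ is the stabilizer of a point $z$ in a group~$M$;

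$\langle u, v \rangle$ is the pairing of a vector $u$ with a covector~$v$;

$\mathfrak g_\beta = \CC e_\beta$ is the root space of a root~$\beta$;

$V(\lambda)$ is the simple $G$-module with highest weight~$\lambda$.

Let $Z \to \Phi$ be a morphism of varieties with $\Phi$ affine and irreducible, and let $K$ be an algebraic closure of the function field of~$\Phi$.
The \textit{geometric generic fiber} is $Z_K = Z \times_\Phi \Spec K$.
It is reduced, because reducedness is preserved by localization and by separable field extensions.
Flat base change \cite[Ch.~III, Proposition~9.3]{Har} gives
\begin{equation} \label{eqn_base_change}
K[Z_K] = \CC[Z] \otimes_{\CC[\Phi]} K.
\end{equation}

\subsection{Facts from invariant theory}

By Hilbert's theorem, a reductive group acting rationally on a finitely generated algebra has a finitely generated algebra of invariants.
Together with the transfer isomorphism $\CC[Y]^H \simeq (\CC[Y] \otimes \CC[G/H])^G$, this yields the next statement.

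\begin{proposition}[{see \cite[\S\,9]{Gr97}}] \label{prop_transfer}
Let $H \subset G$ be a closed subgroup such that $\CC[G/H]$ is finitely generated.
Then $\CC[Y]^H$ is finitely generated for every affine $G$-variety~$Y$.
\end{proposition}

\begin{lemma} \label{lemma_restriction}
Let $Y$ be a closed $G$-stable subvariety of a finite-dimensional $G$-module~$V$.
Then the restriction map $\CC[V]^H \to \CC[Y]^H$ is surjective for every subgroup $H \subset G$.
\end{lemma}

\begin{proof}
By complete reducibility, the surjection $\CC[V] \to \CC[Y]$ has a $G$-equivariant linear section.
This section takes $H$-invariants to $H$-invariants.
\end{proof}

\begin{proposition}[{see \cite{VP}}] \label{prop_HV}
Suppose that $G$ is semisimple and $\lambda \ne 0$.
Let $O \subset V(\lambda)$ be the orbit of highest weight vectors.
Then $\overline O = O \cup \lbrace 0 \rbrace$ and $\CC[\overline O] = \CC[O]$.
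\end{proposition}

\subsection{Additive torsors over elliptic curves}

Let $K$ be an algebraically closed field of characteristic zero.
Consider a smooth connected projective curve $C$ of genus one over~$K$, a line bundle $\mathcal L$ of positive degree on~$C$, and a $\Ga$-torsor $\rho \colon \widetilde C \to C$.
Put
\[
R_a = H^0(\widetilde C, \rho^* \mathcal L^{\otimes a}), \qquad R = \bigoplus_{a \in \ZZ} R_a.
\]
If the torsor is nontrivial, then $\widetilde C$ is isomorphic to the universal vector extension of~$C$, and the failure of finite generation of $R$ is a special case of the results of~\cite{Bri}.
We include a direct proof.

\begin{proposition} \label{prop_torsor}
Suppose that $\rho$ has no section.
Then $R_a = 0$ for $a < 0$, $R_0 = K$, and $\dim_K R_1 = \infty$.
In particular, the $K$-algebra $R$ is not finitely generated.
\end{proposition}

\begin{proof}
Choose a finite cover of $C$ by affine open sets $C_i$ over which the torsor is trivial, and let $s_i$ be the corresponding fiber coordinates.
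The differences $\eta_{ij} = s_j - s_i$ are regular functions on $C_i \cap C_j$.
By hypothesis, the cocycle $(\eta_{ij})$ is not a coboundary.

Let $\mathcal F_d \subset \rho_* \mathcal O_{\widetilde C}$ be the subsheaf of functions of degree at most $d$ in the fiber coordinate, with $\mathcal F_{-1} = 0$.
The coefficient of $s_i^d$ in a section of $\mathcal F_d$ does not depend on~$i$, so there are exact sequences
\[
0 \to \mathcal F_{d-1} \otimes \mathcal L^{\otimes a} \to \mathcal F_d \otimes \mathcal L^{\otimes a} \to \mathcal L^{\otimes a} \to 0.
\]
The space $R_a$ is the increasing union of the spaces $H^0(C, \mathcal F_d \otimes \mathcal L^{\otimes a})$.

For $a < 0$ we have $H^0(C, \mathcal L^{\otimes a}) = 0$, and induction on $d$ gives $R_a = 0$.
Since $H^1(C, \mathcal L) = 0$, induction on $d$ also gives $H^1(C, \mathcal F_d \otimes \mathcal L) = 0$ and $\dim H^0(C, \mathcal F_d \otimes \mathcal L) = (d+1) \deg \mathcal L$.
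Hence $R_1$ is infinite-dimensional.

Assume that $f \in R_0$ has degree exactly $d \ge 1$ in the fiber coordinate.
Over $C_i$ write $f = c s_i^d + b_i s_i^{d-1} + \ldots$.
The coefficient $c$ is a nonzero regular function on~$C$, hence a nonzero constant.
Substituting $s_j = s_i + \eta_{ij}$ into the expression over~$C_j$, we get $b_i = b_j + dc\,\eta_{ij}$.
As $dc \ne 0$, the cocycle $(\eta_{ij})$ is a coboundary, which is a contradiction.
Thus $R_0 = K$.

Finally, in a finitely generated nonnegatively graded algebra with $R_0 = K$ every graded component is finite-dimensional.
\end{proof}

\section{Reduction to linear sections}
\label{sect_reduction}

Fix $n \ge 1$ and a finite-dimensional vector space with a decomposition
\[
S = S^+ \oplus E \oplus F, \qquad E = \CC^{n+1}.
\]
Put $W = E \oplus F$ and let $\pi \colon S \to W$ be the projection along~$S^+$.
Let $X \subset S$ be a locally closed subvariety.
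The vector group $\Gamma = \CC^n$ acts on $X \times W^n$ by
\begin{equation} \label{eqn_action}
(c_1, \ldots, c_n) \cdot (x, w_1, \ldots, w_n) = (x, w_1 + c_1 \pi(x), \ldots, w_n + c_n \pi(x)).
\end{equation}
We are interested in the algebra
\[
A(X) = \CC[X \times W^n]^\Gamma.
\]

Put $\Phi = \Hom(E,F)$ and consider the variety
\[
Z = \lbrace (\varphi, y, u) \in \Phi \times S^+ \times (E \setminus \lbrace 0 \rbrace) \mid (y, u, \varphi(u)) \in X \rbrace.
\]
The fiber of $Z$ over $\varphi \in \Phi$ is identified with the intersection of $X \setminus S^+$ with the preimage under $\pi$ of the graph of~$\varphi$.
Let $K$ be an algebraic closure of $\CC(\Phi)$ and let $Z_K$ be the geometric generic fiber of $Z \to \Phi$.

\begin{proposition} \label{prop_reduction}
If $A(X)$ is finitely generated, then so is the $K$-algebra $K[Z_K]$.
\end{proposition}

\begin{proof}
Put $Y = X \times W^n$.
For a point of $Y$, write $x = (y,u,v)$ and $w_j = (a_j, b_j)$, where $y \in S^+$, $u, a_j \in E$, and $v, b_j \in F$.
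The group $\SL_n$ acts on $Y$ by linear substitutions of $w_1, \ldots, w_n$ and normalizes the action of~$\Gamma$.
So $M = \SL_n \ltimes \Gamma$ acts on~$Y$.
The function
\[
\delta = \det(u, a_1, \ldots, a_n)
\]
is $M$-invariant.
Hence $\CC[Y_\delta]^M = (A(X)[1/\delta])^{\SL_n}$, and this algebra is finitely generated by Hilbert's theorem.

At a point of $Y_\delta$ the vectors $u, a_1, \ldots, a_n$ form a basis of~$E$.
Therefore there is a unique $\varphi \in \Phi$ with $\varphi(u) = v$ and $\varphi(a_j) = b_j$ for all~$j$, and it depends regularly on the point.
The graph of $\varphi$ is the span of $\pi(x), w_1, \ldots, w_n$, so $\varphi$ is constant on $M$-orbits.
We obtain an isomorphism
\[
Y_\delta \simeq \lbrace ((\varphi, y, u), a_1, \ldots, a_n) \in Z \times E^n \mid \det(u, a_1, \ldots, a_n) \ne 0 \rbrace,
\]
under which $M$ changes only the vectors $a_1, \ldots, a_n$.

The map that sends a basis $(u, a_1, \ldots, a_n)$ of $E$ to the pair formed by its first vector and its determinant is a Zariski locally trivial principal $M$-bundle over $(E \setminus \lbrace 0 \rbrace) \times \CC^\times$.
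By the above isomorphism, $Y_\delta \to Z \times \CC^\times$ is the pullback of this bundle.
Consequently,
\[
\CC[Y_\delta]^M = \CC[Z] \otimes \CC[\delta, \delta^{-1}].
\]
Setting $\delta = 1$, we see that $\CC[Z]$ is finitely generated.
Now apply~(\ref{eqn_base_change}).
\end{proof}

\section{Linear sections of the spinor cone}
\label{sect_spinor}

In this section, $S$ is a half-spin module of $\Spin_{10}$ and $X \subset S$ is the orbit of highest weight vectors, that is, the set of nonzero pure spinors.
Let $\theta$ be the highest root of $\Spin_{10}$ and put $S^+ = e_\theta S$.

\subsection{Equations}
\label{subsec_equations}

Consider the homomorphism
\[
\SL_2 \times \SL_2 \times \SL_4 = \Spin_4 \times \Spin_6 \to \Spin_{10}
\]
whose image contains the maximal torus and whose first factor corresponds to the roots~$\pm\theta$.
Let $J$ and $J'$ be the tautological modules of the two factors~$\SL_2$.
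For a suitable four-dimensional simple $\SL_4$-module~$E$, the standard branching rules give
\begin{equation} \label{eqn_branching}
S \simeq (J \otimes E) \oplus (J' \otimes E^*), \qquad \CC^{10} \simeq (J \otimes J') \oplus \wedge^2 E.
\end{equation}
Choose weight bases of $J$, $J'$, and~$E$.
Then elements of $S$ become quadruples
\[
(y, u, v, v') \in E \oplus E \oplus E^* \oplus E^*,
\]
ordered so that $S^+$ is the first summand.
This is the setting of \S\,\ref{sect_reduction} with $n = 3$ and $F = E^* \oplus E^*$.

We write $u_1, \ldots, u_4$ for the coordinates of $u \in E$, and we use the dual coordinates on~$E^*$.
Bivectors are regarded as skew-symmetric matrices, so that $(u \wedge y)_{ij} = u_i y_j - u_j y_i$.
For $v, v' \in E^*$, define $v \times v' \in \wedge^2 E$ by
\[
(v \times v')_{ij} = \sgn(i,j,k,l)\,(v_k v'_l - v_l v'_k), \qquad \lbrace i,j,k,l \rbrace = \lbrace 1,2,3,4 \rbrace.
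\]
This is the image of $v \wedge v'$ under an $\SL_4$-isomorphism $\wedge^2 E^* \simeq \wedge^2 E$.
If $v$ and $v'$ are linearly independent, then $v \times v'$ spans the exterior square of the plane $\ker v \cap \ker v'$.

\begin{lemma} \label{lemma_equations}
After multiplying the coordinate $y$ by a nonzero constant, the set $X \cup \lbrace 0 \rbrace$ is given by the equations
\begin{equation} \label{eqn_spinor}
\langle u, v \rangle = \langle u, v' \rangle = \langle y, v \rangle = \langle y, v' \rangle = 0, \qquad u \wedge y = v \times v'.
\end{equation}
\end{lemma}

\begin{proof}
It is classical that $X \cup \lbrace 0 \rbrace$ is the zero set of a space $I$ of quadratic forms on $S$ that is isomorphic to $\CC^{10}$ as a $\Spin_{10}$-module; see, for instance, \cite[\S\,1]{Muk}.
By~(\ref{eqn_branching}), the module $J \otimes J'$ occurs exactly once in the space of all quadratic forms on~$S$, and it is spanned by the four pairings in~(\ref{eqn_spinor}).
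The module $\wedge^2 E$ occurs exactly twice: one copy is spanned by the entries of $u \wedge y$ and another by those of $v \times v'$.
Thus $I$ is spanned by the four pairings and the entries of $a\, u \wedge y - b\, v \times v'$ for some $(a,b) \ne (0,0)$.

The weights of $I$ have multiplicity one and form a single orbit of the Weyl group.
So all weight vectors in $I$ have the same rank as quadratic forms.
The weight vector $\langle u, v \rangle$ has rank~$8$.
Hence the weight vector $a(u \wedge y)_{12} - b (v \times v')_{12}$ also has rank~$8$, which forces $ab \ne 0$.
It remains to take $(a/b)y$ as the new coordinate~$y$.
\end{proof}

The next lemma holds over any field containing~$\CC$.

\begin{lemma} \label{lemma_fibers}
Suppose that $u \ne 0$ and $\langle u, v \rangle = \langle u, v' \rangle = 0$.
\begin{enumerate}[label=\textup{(\alph*)},ref=\textup{\alph*}]
\item \label{lemma_fibers_a}
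The solutions $y$ of the equation $u \wedge y = v \times v'$ form a coset of the line spanned by~$u$, and all of them satisfy~\textup{(\ref{eqn_spinor})}.

\item \label{lemma_fibers_b}
If $u_i \ne 0$, then the unique solution with $y_i = 0$ is given by $y_j = (v \times v')_{ij}/u_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{lemma_fibers_a})
If $v$ and $v'$ are linearly dependent, then $v \times v' = 0$ and the solutions are the multiples of~$u$.
Otherwise $v \times v'$ spans the exterior square of the plane $\ker v \cap \ker v'$, which contains~$u$.
Then a solution exists, is unique modulo~$u$, and lies in this plane.

(\ref{lemma_fibers_b})
If $y_i = 0$, then $(u \wedge y)_{ij} = u_i y_j$.
\end{proof}

\subsection{The generic section}
\label{subsec_generic}

A point of $\Phi = \Hom(E,F)$ is a pair $\varphi = (\varphi_1, \varphi_2)$ of linear maps $E \to E^*$.
With it we associate two quadratic forms and a quadratic map to $\wedge^2 E$:
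\[
q_1(u) = \langle u, \varphi_1(u) \rangle, \qquad q_2(u) = \langle u, \varphi_2(u) \rangle, \qquad \omega(u) = \varphi_1(u) \times \varphi_2(u).
\]

Let $\varphi \in \Phi(K)$ be the generic point and put $E_K = E \otimes K$.
Every pair of quadratic forms arises from some point of~$\Phi$.
Hence the equations $q_1 = q_2 = 0$ define a smooth complete intersection $C \subset \PP(E_K) = \PP^3_K$, which is a connected curve of genus one.
As for any smooth complete intersection of positive dimension (see \cite[Ch.~II, Exercise~8.4]{Har}), the following hold:
\begin{enumerate}[label=\textup{(C\arabic*)},ref=\textup{C\arabic*}]
\item \label{C1}
every global section of $\mathcal O_C(1)$ is the restriction of a linear form;

\item \label{C2}
every quadratic form vanishing on $C$ is a linear combination of $q_1$ and~$q_2$.
\end{enumerate}
Let $\widehat C \subset E_K \setminus \lbrace 0 \rbrace$ be the punctured cone over~$C$.
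Recall from \S\,\ref{subsec_notation} that $Z_K$ is reduced.
By Lemmas~\ref{lemma_equations} and~\ref{lemma_fibers}(\ref{lemma_fibers_a}), it is the variety
\[
Z_K = \lbrace (y,u) \in E_K \times \widehat C \mid u \wedge y = \omega(u) \rbrace.
\]
This variety is stable under simultaneous scaling of $y$ and~$u$.
Let $\widetilde C$ be its image in $\PP(E_K \oplus E_K)$, and let $\rho \colon \widetilde C \to C$ be induced by $(y,u) \mapsto u$.

\begin{proposition} \label{prop_is_torsor}
The action $(y,u) \mapsto (y + su, u)$ of $\Ga$ makes $\rho$ a $\Ga$-torsor, and
\[
K[Z_K] = \bigoplus_{a \in \ZZ} H^0(\widetilde C, \rho^* \mathcal O_C(a)).
\]
\end{proposition}

\begin{proof}
Let $C_i \subset C$ and $\widehat C_i \subset \widehat C$ be the open sets where $u_i \ne 0$, and put $s_i = y_i/u_i$.
By Lemma~\ref{lemma_fibers}, the map $(y,u) \mapsto (u, s_i)$ is an isomorphism from the part of $Z_K$ lying over $\widehat C_i$ onto $\widehat C_i \times \mathbb A^1$.
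Its inverse is given by $y_j = \omega(u)_{ij}/u_i + s_i u_j$.
The function $s_i$ is invariant under scaling, and $\Ga$ acts on it by translations.
So $\rho^{-1}(C_i) \simeq C_i \times \Ga$, and $\rho$ is a torsor.

These charts also show that $Z_K = \widetilde C \times_C \widehat C$.
In other words, $Z_K$ is the complement of the zero section in the total space of $\rho^* \mathcal O_C(-1)$.
The formula for $K[Z_K]$ is the decomposition of this algebra by homogeneous degree.
\end{proof}

\subsection{Nontriviality of the torsor}

For $\varphi \in \Phi$, define a linear map
\[
\Theta_\varphi \colon \CC \oplus \mathfrak{sl}(E) \oplus \wedge^2 E \oplus \wedge^2 E \to \mathrm S^2 E^* \otimes \wedge^2 E
\]
by sending $(c, \psi, \xi, \zeta)$ to the quadratic map
\begin{equation} \label{eqn_Theta}
u \mapsto c\, \omega(u) + u \wedge \psi(u) + q_1(u)\, \xi + q_2(u)\, \zeta.
\end{equation}
The same formula defines a $K$-linear map for every $\varphi \in \Phi(K)$.

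\begin{lemma} \label{lemma_injective}
If $\varphi \in \Phi(K)$ is the generic point, then $\Theta_\varphi$ is injective.
\end{lemma}

\begin{proof}
The matrix entries of $\Theta_\varphi$ are polynomials in~$\varphi$, and injectivity means that some maximal minor is nonzero.
So it is enough to find one complex point at which the map is injective.
Take
\[
\varphi_1(u) = (u_1, u_2, u_3, u_4), \qquad \varphi_2(u) = (u_1, 2u_2, 3u_3, 4u_4),
\]
and suppose that the map~(\ref{eqn_Theta}) is zero.
Let $\lbrace i,j,k,l \rbrace = \lbrace 1,2,3,4 \rbrace$.
Restrict the $(i,j)$-entry of~(\ref{eqn_Theta}) to the plane $u_i = u_j = 0$.
The term $u \wedge \psi(u)$ contributes nothing, and we get the identity
\[
\pm\, c\,(l-k)\, u_k u_l + (\xi_{ij} + k \zeta_{ij})\, u_k^2 + (\xi_{ij} + l \zeta_{ij})\, u_l^2 = 0.
\]
As $k \ne l$, it follows that $c = \xi_{ij} = \zeta_{ij} = 0$.
This holds for all $i \ne j$, so $u \wedge \psi(u) = 0$ for all~$u$.
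Then $\psi$ is a scalar operator.
Being traceless, it is zero.
\end{proof}

\begin{proposition} \label{prop_nontrivial}
The torsor $\rho \colon \widetilde C \to C$ has no section.
\end{proposition}

\begin{proof}
Since $Z_K = \widetilde C \times_C \widehat C$, a section of $\rho$ would give a morphism $\psi \colon \widehat C \to E_K$, homogeneous of degree one, with $u \wedge \psi(u) = \omega(u)$ for all $u \in \widehat C$.
By~(\ref{C1}), $\psi$ is the restriction of a linear operator on~$E_K$.
Adding a scalar operator to $\psi$ does not change $u \wedge \psi(u)$, so we may assume that $\psi$ is traceless.
The entries of $\omega(u) - u \wedge \psi(u)$ are quadratic forms vanishing on~$C$.
By~(\ref{C2}), there are $\xi, \zeta \in \wedge^2 E_K$ such that
\[
\omega(u) - u \wedge \psi(u) = q_1(u)\, \xi + q_2(u)\, \zeta \quad \text{for all } u \in E_K.
\]
Thus $\Theta_\varphi(-1, \psi, \xi, \zeta) = 0$, contrary to Lemma~\ref{lemma_injective}.
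\end{proof}

\begin{corollary} \label{crl_spinor}
Let $X \subset S$ be the variety of nonzero pure spinors and let $W = S/e_\theta S$.
Then the algebra $A(X) = \CC[X \times W^3]^\Gamma$ of invariants of the action~\textup{(\ref{eqn_action})} is not finitely generated.
\end{corollary}

\begin{proof}
Propositions~\ref{prop_is_torsor}, \ref{prop_nontrivial}, and~\ref{prop_torsor} show that $K[Z_K]$ is not finitely generated.
Now apply Proposition~\ref{prop_reduction}.
\end{proof}

\section{The subgroup of \texorpdfstring{$\mathsf E_8$}{E8}}
\label{sect_E8}

From now on, $G$ is simple of type~$\mathsf E_8$ and $H$ is the subgroup defined by~(\ref{eqn_h}).

\subsection{Description of \texorpdfstring{$H$}{H}}

Let $\mathfrak g = \bigoplus_{j=-4}^{4} \mathfrak g(j)$ be the grading in which $\mathfrak g_\beta$ has degree $m_6(\beta)$.
Let $P \supset B$ be the corresponding maximal parabolic subgroup, with Levi subgroup $L \supset T$ and unipotent radical~$P_u$.
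The Lie algebras of $L$ and $P_u$ are $\mathfrak g(0)$ and $\bigoplus_{j \ge 1} \mathfrak g(j)$, respectively.
The derived group of $L$ is $\Spin_{10} \times \SL_3$, where the factors have simple roots $\alpha_1, \ldots, \alpha_5$ and $\alpha_7, \alpha_8$.

The $L$-module $\mathfrak g(1)$ is simple with lowest weight~$\alpha_6$.
This weight pairs to $-1$ with the coroots of $\alpha_5$ and $\alpha_7$, and to zero with the other simple coroots of~$L$.
Therefore
\[
\mathfrak g(1) \simeq S \otimes \CC^3,
\]
where $S$ is the half-spin module of $\Spin_{10}$ whose lowest weight is the restriction of~$-\varpi_5$.
Fix a lowest weight vector $x_0 \in S$, so that $X = \Spin_{10} \cdot x_0$.
We keep the notation $\theta$, $S^+$, $W$, and $\pi$ from \S\S\,\ref{sect_reduction},\,\ref{sect_spinor}.

\begin{lemma} \label{lemma_h}
One has $\mathfrak h = (S^+ \otimes \CC^3) \oplus \bigoplus_{j \ge 2} \mathfrak g(j)$ and $\dim \mathfrak h = 61$.
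\end{lemma}

\begin{proof}
The highest root of $\Spin_{10}$ is $\theta = \alpha_1 + \alpha_2 + 2\alpha_3 + 2\alpha_4 + \alpha_5$.
Pairing it with the simple roots, we find that
\[
\langle \beta, \theta^\vee \rangle = m_3(\beta) - m_6(\beta)
\]
for every root $\beta$ of~$G$.

Only positive roots occur in~$\mathfrak h$.
A positive root with $m_6(\beta) = 0$ is a root of~$L$, so it has $m_3(\beta) \le 2$ and does not occur.
Every root with $m_6(\beta) \ge 2$ occurs.
A root with $m_6(\beta) = 1$ occurs if and only if $m_3(\beta) \ge 2$, that is, if and only if $\langle \beta, \theta^\vee \rangle \ge 1$.
By~(\ref{eqn_branching}), the weight spaces of $S$ satisfying this last inequality span~$S^+$.
This proves the first claim.

Since $\dim P_u = 120 - 20 - 3 = 97$ and $\dim \mathfrak g(1) = 48$, we get $\dim \mathfrak h = 12 + 49 = 61$.
\end{proof}

Let $\kappa \colon P_u \to \mathfrak g(1)$ send an element to the degree one component of its logarithm.
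By the Baker--Campbell--Hausdorff formula, $\kappa$ is a homomorphism onto the additive group of~$\mathfrak g(1)$.
It is equivariant for the action of $L$ by conjugation.
By Lemma~\ref{lemma_h}, $H$ is the kernel of the surjective homomorphism
\begin{equation} \label{eqn_tau}
\tau = (\pi \otimes \mathrm{id}) \circ \kappa \colon P_u \to W \otimes \CC^3 = W^3.
\end{equation}

\subsection{Invariants on the orbit of highest weight vectors}

The module $V = V(\varpi_5)$ has lowest weight~$-\varpi_5$.
Fix a lowest weight vector $z \in V$ and put $O = Gz$.
This is the orbit of highest weight vectors in~$V$.

\begin{lemma} \label{lemma_big_open}
The orbit $Pz$ is open in $O$, and $\CC[O] = \CC[Pz]$.
\end{lemma}

\begin{proof}
Let $Q$ be the stabilizer of the line $\CC z$.
It is the maximal parabolic subgroup that corresponds to $\alpha_5$ and contains the Borel subgroup opposite to~$B$.
The map $O \to G/Q$ is a $\CC^\times$-bundle.
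Since $Tz = \CC^\times z$, the orbit $Pz$ is the full preimage of $PQ/Q$.

By the Bruhat decomposition, the only $B$-orbits of codimension at most one in $G/Q$ are $BQ/Q$ and $Br_5Q/Q$, where $r_5$ is the reflection in~$\alpha_5$.
As $r_5$ has a representative in~$L$, both are contained in $PQ/Q$.
Thus $Pz$ is open in the smooth variety~$O$, and its complement has codimension at least two.
\end{proof}

\begin{lemma} \label{lemma_stabilizer}
Put $N = P_u \cap G_z$.
\begin{enumerate}[label=\textup{(\alph*)},ref=\textup{\alph*}]
\item \label{lemma_stabilizer_a}
There is a $\Spin_{10}$-equivariant linear isomorphism from the span of $Lz$ onto $S$ that takes $z$ to $x_0$ and $Lz$ to~$X$.

\item \label{lemma_stabilizer_b}
$P_z = L_z \ltimes N$.

\item \label{lemma_stabilizer_c}
If $l \in L$ and $x \in X$ corresponds to~$lz$, then $\kappa(lNl^{-1}) = x \otimes \CC^3$.
\end{enumerate}
\end{lemma}

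\begin{proof}
(\ref{lemma_stabilizer_a})
The span $V_0$ of $Lz$ is a simple $L$-module with lowest weight~$-\varpi_5$.
The factor $\SL_3$ acts on it trivially, and the center of $L$ acts by scalars.
As a $\Spin_{10}$-module, $V_0$ is simple and has the same lowest weight as~$S$.
This gives an isomorphism with $z \mapsto x_0$.
Since $X$ is stable under scaling, the image of $Lz$ is~$X$.

(\ref{lemma_stabilizer_b})
The module $V$ has a grading $V = \bigoplus_{j \ge 0} V_j$, compatible with that of~$\mathfrak g$, whose lowest component is~$V_0$.
For $p \in P_u$ and $l \in L$, the component of $plz$ in $V_0$ is~$lz$.
So $plz = z$ implies $lz = z$, and then $pz = z$.

(\ref{lemma_stabilizer_c})
The group $N$ is unipotent, hence connected, and it is normalized by~$T$.
For a positive root $\beta$, one has $e_\beta z = 0$ if and only if $m_5(\beta) = 0$.
The support of a root is connected, so the roots with $m_5(\beta) = 0$ and $m_6(\beta) > 0$ are
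\[
\alpha_6, \qquad \alpha_6 + \alpha_7, \qquad \alpha_6 + \alpha_7 + \alpha_8.
\]
Thus the Lie algebra of $N$ is the $\SL_3$-submodule of $\mathfrak g(1)$ generated by~$e_{\alpha_6}$, and $\kappa(N) = x_0 \otimes \CC^3$.

Write $l$ as the product of an element $g \in \Spin_{10}$, an element of~$\SL_3$, and a central element of~$L$.
Then $\kappa(lNl^{-1}) = l(x_0 \otimes \CC^3) = gx_0 \otimes \CC^3$, and $x$ is a nonzero multiple of~$gx_0$.
\end{proof}

\begin{proposition} \label{prop_iso}
The algebra $\CC[\overline O]^H$ is isomorphic to $\CC[X \times W^3]^\Gamma$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop_HV} and Lemma~\ref{lemma_big_open}, $\CC[\overline O]^H$ is the algebra of regular functions on $P$ that are invariant under $H$ on the left and under $P_z$ on the right.
By Lemma~\ref{lemma_stabilizer}(\ref{lemma_stabilizer_b}), the second condition means right invariance under both $L_z$ and~$N$.

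Multiplication identifies $P$ with $P_u \times L$ as a variety, and Lemma~\ref{lemma_stabilizer}(\ref{lemma_stabilizer_a}) identifies $L/L_z$ with~$X$.
In view of~(\ref{eqn_tau}), the regular functions on $P$ that are left $H$-invariant and right $L_z$-invariant are exactly those of the form
\[
pl \mapsto f(lz, \tau(p)) \qquad (p \in P_u, \ l \in L)
\]
with $f \in \CC[X \times W^3]$.

For $\nu \in N$ we have $pl\nu = (p \cdot l \nu l^{-1})\, l$.
So right multiplication by $\nu$ leaves $x = lz$ unchanged and adds $\tau(l \nu l^{-1})$ to~$\tau(p)$.
By Lemma~\ref{lemma_stabilizer}(\ref{lemma_stabilizer_c}), as $\nu$ runs over $N$, the vector $\tau(l \nu l^{-1})$ runs over $\pi(x) \otimes \CC^3$.
Hence right invariance under $N$ is equivalent to invariance of $f$ under the action~(\ref{eqn_action}).
\end{proof}

\subsection{The main result}

\begin{proof}[Proof of Theorem~\textup{\ref{thm_main}}]
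(\ref{thm_main_a})
Combine Proposition~\ref{prop_iso} with Corollary~\ref{crl_spinor}.

(\ref{thm_main_b})
As $\overline O$ is an affine $G$-variety, this follows from (\ref{thm_main_a}) and Proposition~\ref{prop_transfer}.

(\ref{thm_main_c})
By Lemma~\ref{lemma_restriction}, $\CC[V(\varpi_5)]^H$ maps onto $\CC[\overline O]^H$.
So it is not finitely generated by~(\ref{thm_main_a}).

Next, a complex semisimple Lie algebra is generated by two elements~\cite{Kur}.
Let $\gamma \in \mathfrak g \oplus \mathfrak g$ be a generating pair.
Its stabilizer is the center of~$G$, which is trivial.
If the orbit $G\gamma$ were not closed, the Hilbert--Mumford criterion \cite[Theorem~1.4]{Kem} would provide a nontrivial one-parameter subgroup $\lambda$ such that $\lim_{t \to 0} \lambda(t)\gamma$ exists.
Both members of $\gamma$ would then lie in a proper parabolic subalgebra, which is impossible.
So $G\gamma$ is closed and isomorphic to~$G$.
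By Lemma~\ref{lemma_restriction}, $\CC[\mathfrak g \oplus \mathfrak g]^H$ maps onto the algebra of left $H$-invariant regular functions on~$G$.
Inversion in $G$ identifies this algebra with $\CC[G/H]$, and (\ref{thm_main_b}) completes the proof.
\end{proof}

\begin{remark}
By~(\ref{eqn_h}), $H$ is normal even in the parabolic subgroup whose Levi subgroup has all simple roots except $\alpha_3$ and~$\alpha_6$.
This Levi subgroup is of type $\mathsf A_1 \times \mathsf A_3 \times \mathsf A_2$.
\end{remark}

\begin{remark}
The groups and modules in Theorem~\ref{thm_main} are defined over~$\QQ$.
Taking invariants commutes with field extensions, and an algebra is finitely generated if and only if it becomes so after a field extension.
Hence the theorem holds for the split group of type $\mathsf E_8$ over every field of characteristic zero.
In characteristic $p > 0$ the proof breaks down at Proposition~\ref{prop_torsor}, because every $\Ga$-torsor over an elliptic curve then carries nonconstant regular functions; see~\cite{Bri}.
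\end{remark}

\end{document}
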